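\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fk}{{\mathfrak{k}}}
\newcommand{\fl}{{\mathfrak{l}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fn}{{\mathfrak{n}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\fs}{{\mathfrak{s}}}
\newcommand{\fu}{{\mathfrak{u}}}
\newcommand{\fz}{{\mathfrak{z}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cR}{{\mathcal{R}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\begin{document}

\title[Killing tensors]{Killing tensors on normal homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
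\begin{abstract}
We determine the Killing tensors of every rank on any compact normal
homogeneous space. They form a free module over the invariant tensors, with a
basis given by the holomorphic symmetric tensors on a flag manifold. In
dimension at least three, unless the curvature is constant and positive, every
conformal Killing tensor is the trace-free part of a Killing tensor. We also
prove Eastwood's conjectured formula for the Poincar\'e series of the Killing
tensors on complex projective space.
\end{abstract}
\maketitle

\section{Introduction}
A symmetric tensor field $\sigma_{bc\cdots d}$ on a Riemannian manifold is
called a {\em Killing tensor\/} if
$$\nabla_{(a}\sigma_{bc\cdots d)}=0,$$
that is, if the polynomial it defines on the tangent bundle is constant along
geodesics. A trace-free symmetric tensor is a {\em conformal Killing tensor\/}
if the trace-free part of $\nabla_{(a}\sigma_{bc\cdots d)}$ vanishes. Killing
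tensors form a graded algebra under the symmetric product, and their trace-free
parts are conformal Killing.

On the round sphere this algebra is generated by the Killing fields
(e.g.~\cite{T}). Eastwood~\cite{E} identified the Killing tensors of each rank
on $\CP_n$, found their dimensions, and showed that the Killing fields generate
here too (see also Sumitomo and Tandai~\cite{ST}). They do not generate on
${\mathbb{HP}}_n$ for $n\geq3$, on the Cayley plane, or on $E_6/F_4$
\cite{MN1,EL}. Dearricott and Nikolayevsky~\cite{DN} found generators
on~${\mathbb{HP}}_n$, and Nienhaus~\cite{N} treated compact Lie groups. The most
general result to date is due to Jentsch~\cite{J}. He shows that, on a compact
symmetric space, the Killing tensors are the normalisation of the algebra
generated by the Killing fields, and he finds generators case by case.

In this article we drop the assumption that the space is symmetric. Let $U$ be
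a compact connected Lie group with an invariant inner product on its Lie
algebra~$\fu$. Let $K$ be any closed subgroup and write $\fu=\fk\oplus\fm$
orthogonally. With the induced metric, $M=U/K$ is a {\em normal homogeneous
space}. Examples include compact symmetric spaces, Stiefel manifolds, flag
manifolds, and compact isotropy irreducible spaces. The adjoint orbit $F$ of a
generic element of $\fm$ is a complex flag manifold. (For $M=\CP_n$ it is the
manifold of oriented geodesics.) We consider three graded algebras:
\begin{itemize}
\item $\cK$, the complexified algebra of Killing tensors on $M$,
\item $\cI=\C[\fm]^K$, the $U$-invariant symmetric tensors on $M$, all of which
are Killing,
\item $\cR=\bigoplus_kH^0(F,\bigodot^k\!TF)$, the holomorphic symmetric tensors
on $F$.
\end{itemize}
Let $\cI_+$ denote the part of $\cI$ of positive degree.

\begin{thm}\label{main}
On any compact normal homogeneous space, $\cK$ is a free $\cI$-module and
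$\cK/\cI_+\cK\cong\cR$ as graded algebras with an action of\/~$U$. In
particular, as a representation of\/~$U$, the space of complex Killing tensors
of rank $k$ is
$$\textstyle\bigoplus_{i+j=k}\big(\bigodot^i\fm_\C\big)^K\otimes
H^0\big(F,\bigodot^j\!TF\big).$$
\end{thm}

This gives the dimension in every rank by a single formula
(\S\ref{dimensions}). It also decides the question of generation. Write
$\fg=\fu_\C$.

\begin{cor}\label{generate}
The Killing tensors on $M$ are generated by the invariant tensors and the
Killing fields from $\fu$ if and only if the moment map $T^*F\to\fg$ is
birational onto a normal variety. This is so for every $K$ when
$U={\mathrm{SU}}(n)$, and for every $U$ when the generic isotropy algebra of
$\fk$ acting on $\fm$ is Abelian.
\end{cor}

The same method determines the conformal Killing tensors.

\begin{thm}\label{conformal}
Let $M$ be a compact normal homogeneous space of dimension at least\/~$3$, not
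of constant positive curvature. Then every conformal Killing tensor on $M$ is
the trace-free part of a Killing tensor.
\end{thm}

The round sphere is a genuine exception, and its conformal Killing tensors are
well understood~\cite{E05}. Conformal Killing tensors of rank $2$ on compact
products were studied in~\cite{HMS}, and a computation in low rank on $\CP_2$ is
reported in~\cite[\S5]{E}. In arbitrary rank, Theorem~\ref{conformal} appears
to be new even for $\CP_n$, where it strengthens the generation theorem
of~\cite{E} as follows.

\begin{cor}\label{cpn}
For $n\geq2$, every conformal Killing tensor on $\CP_n$ is the trace-free part
of a polynomial in the Killing fields. Those of rank $k$ form the
representation $H^0(F,\bigodot^k\!TF)$ after complexification, where $F$ is the
manifold of incident points and hyperplanes in~$\CP_n$.
\end{cor}

In \S\ref{orbit} we ask which other invariant metrics obey Theorem~\ref{main}.
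It is necessary that every geodesic be the orbit of a one-parameter subgroup,
and we show that this is also sufficient, apart from finitely many members of a
natural pencil of metrics. In \S\ref{series} we prove the formula conjectured
in~\cite[\S7]{E} for the Poincar\'e series of~$\CP_n$.

Several ideas in the proofs come from elsewhere. The reduction to covariants in
\S\ref{equation} is used for Lie groups in~\cite{N}, and finding a basis of
covariants by a codimension two argument goes back to Kostant~\cite{Ko} and
Panyushev~\cite{P2}. The algebraic framework is due to Knop~\cite{Kn1,Kn2}, who
factorises the moment map of a cotangent bundle through a finite cover of its
image, uses degenerations of the isotropy algebra, and computes the resulting
Poisson commutants~\cite[\S9]{Kn2}. The varieties in \S\ref{flag} were studied
by Broer~\cite{B2}. Both authors' results are also used in~\cite{J}, and
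\S\S\ref{regular}--\ref{flag} may be read as a direct treatment of the part of
their theory that we need.

\section{The Killing equation}\label{equation}
Let $G$ be the complexification of $U$ and extend the inner product bilinearly
to~$\fg$. Subscripts, as in $\fg_X$, $\fu_X$, $\fk_X$, or $G_X$, denote
centralisers.

A symmetric tensor on $M$ is a function $f(u,X)$ on $U\times\fm$, polynomial
in~$X$, such that $f(uk,X)=f(u,\Ad_kX)$ for $k\in K$. The geodesic flow is
$(u,X)\mapsto(u\exp tX,X)$. The Killing tensors of a given rank form a
finite-dimensional space, as do the conformal Killing tensors when
$\dim M\geq3$~\cite{BCEG}. By the Peter--Weyl theorem, we therefore need only
consider functions
$$f(u,X)=v^*\big(u\,\phi(X)\big),$$
where $V$ is an irreducible representation of~$U$, $v^*\in V^*$, and
$\phi:\fm_\C\to V$ is a {\em covariant}, meaning a $K$-equivariant polynomial
map. The Killing equation becomes
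\begin{equation}\label{killing}X\cdot\phi(X)=0.\end{equation}
The conformal Killing equation asks that (\ref{killing}) hold on the null cone
$$C=\{X\in\fm_\C\mid\langle X,X\rangle=0\},$$
and taking the trace-free part amounts to restricting $\phi$ to~$C$.

\begin{prop}\label{prolong}
A covariant satisfies \eqref{killing} if and only if\/ $\fg_X\cdot\phi(X)=0$
for every $X\in\fm$.
\end{prop}
\begin{proof} One direction is clear, since $X\in\fg_X$. For the other, note
that $X$ is semisimple, so $V=V^X\oplus XV$ and $\fg=\fg_X\oplus[X,\fg]$. Let
$\pi_X:\fg\to\fg_X$ be the orthogonal projection. For $v\in V^X$ and $Y\in\fg$,
the component of $Yv$ in $V^X$ is $\pi_X(Y)v$. Differentiating (\ref{killing})
in the direction $Y\in\fm$ gives $Y\phi(X)\in XV$, whence
\begin{equation}\label{derivative}\pi_X(Y)\cdot\phi(X)=0.\end{equation}
Now $\pi_X(\fm)$ is the orthogonal complement of $\fk_X$ in~$\fu_X$, and
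$\fk_X$ annihilates $\phi(X)$ by equivariance.
\end{proof}

\section{Regular elements}\label{regular}
Call $X\in\fm_\C$ {\em regular\/} if $\dim\fg_X$ is as small as possible for an
element of~$\fm_\C$. The following argument is that of Duflo and
Vergne~\cite{DV}.

\begin{prop}\label{derived}
If $X$ is regular, then $[\fg_X,\fg_X]\subset\fk_\C$.
\end{prop}
\begin{proof} The skew form $\omega_Y(\xi,\eta)=\langle Y,[\xi,\eta]\rangle$
has kernel~$\fg_Y$. If $\omega_Y$ were non-zero on $\fg_X$ for some
$Y\in\fm_\C$, then $\omega_{X+tY}$ would have greater rank than $\omega_X$ for
small $t\neq0$. So $[\fg_X,\fg_X]$ is orthogonal to~$\fm_\C$.
\end{proof}

Fix a regular $X_0\in\fm$ for which $\dim\fk_{X_0}$ is also minimal. This is
what `generic' meant in the introduction. Put $L=G_{X_0}$ and write
$$\fg=\bar\fn\oplus\fl\oplus\fn$$
for the decomposition into the negative, zero, and positive eigenspaces of
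$i\ad X_0$. Let $P$ be the parabolic subgroup with Lie algebra
$\fp=\fl\oplus\fn$, so that $F=G/P$. Let $\fz$ be the centre of $\fl$ and put
$\fz^\circ=\{\lambda\in\fz\mid\fg_\lambda=\fl\}$. Finally, let $\fa$ be the
orthogonal complement of $\fk_{X_0}$ in $\fu_{X_0}$ and put $r=\dim\fa$. Then
$X_0\in\fa$, and $\fa\subset\fz$ by Proposition~\ref{derived}.

We shall use two standard facts. The first is Richardson's theorem, in the
following form (see~\cite{BK}).
\begin{itemize}
\item[(R)] For $\lambda\in\fz$, every $x\in\lambda+\fn$ has
$\dim\fg_x\geq\dim\fl$, with equality on a dense open subset of $\lambda+\fn$.
If $\lambda\in\fz^\circ$, then $\exp\fn$ acts simply transitively on
$\lambda+\fn$.
\item[(S)] Near any $\lambda\in\fz^\circ$, the set
$\{x\in\fg\mid\dim\fg_x\geq\dim\fl\}$ is a submanifold, consisting of
conjugates of nearby points of~$\fz^\circ$.
\end{itemize}
The second holds because $G\times_L\fl\to\fg$ is a local biholomorphism at
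$[1,\lambda]$, and $\fg_y\subset\fl$ for all $y\in\fl$ near~$\lambda$.

\begin{prop}\label{degenerate}
There are linear maps $\iota_t:\fa_\C\oplus\fn\to\fg$, each with image in a
$G$-conjugate of\/~$\fm_\C$, which tend to the inclusion as $t\to\infty$.
\end{prop}
\begin{proof} Suppose $\xi\in\fk_\C\cap\bar\fp$ and decompose it as
$\sum_{c\leq0}\xi_c$ into eigenvectors of $i\ad X_0$. Since
$[\xi,\bar\xi]\in\fk_\C$, we have
$$\textstyle0=i\langle X_0,[\xi,\bar\xi]\rangle
=\langle i[X_0,\xi],\bar\xi\rangle=\sum_cc\,|\xi_c|^2.$$
Thus $\fk_\C\cap\bar\fp=\fk_\C\cap\fl$. Taking orthogonal complements gives
$\fm_\C+\bar\fn=\bar\fn\oplus\fa_\C\oplus\fn$. Choose a basis of
$\fa_\C\oplus\fn$ consisting of eigenvectors. For a basis vector $\xi$ with
eigenvalue $c\geq0$, choose $\xi'\in\bar\fn$ with $\xi+\xi'\in\fm_\C$, and set
$\iota_t(\xi)=e^{-ct}\Ad_{\exp(itX_0)}(\xi+\xi')$.
\end{proof}

\begin{prop}\label{codim}
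The irregular elements have codimension at least\/ $2$ in~$\fm_\C$. If
$r\geq2$, then the irregular elements of $C$ have codimension at least\/ $3$
in~$\fm_\C$, and $C$ meets $G\fz^\circ$.
\end{prop}
\begin{proof} Let $Z\subset\fg$ be a closed $G$-invariant algebraic cone,
meeting $\fa_\C\oplus\fn$ in codimension~$c$. There is a $c$-dimensional
subspace $\Pi\subset\fa_\C\oplus\fn$ that meets $Z$ only at the origin. For
large~$t$, the same is true of $\iota_t(\Pi)$, and hence of a $c$-dimensional
subspace of~$\fm_\C$. So $Z$ meets $\fm_\C$ in codimension at least~$c$.

Take $Z=\{x\mid\dim\fg_x>\dim\fl\}$, which we may suppose to be non-empty.
By~(R), it meets $\lambda+\fn$ in a proper closed subset for every
$\lambda\in\fa_\C$, and misses it unless $\lambda$ lies on one of finitely many
root hyperplanes. Hence $c\geq2$. These hyperplanes are complexifications of
real ones, so if $r\geq2$ the form $\langle\lambda,\lambda\rangle$ does not
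vanish identically on any of them. As
$\langle x,x\rangle=\langle\lambda,\lambda\rangle$ for $x\in\lambda+\fn$, the
null vectors in $Z$ form a cone with $c\geq3$.

Lastly, if $r\geq2$, choose $Y\in\fa$ orthogonal to $X_0$ and of the same
length. Then $X_0+iY$ is null and lies in~$\fz^\circ$. For large $t$ there are
complex numbers $z_t\to i$ such that $\iota_t(X_0+z_tY)$ is null. This vector is
conjugate to an element of~$C$, and it lies in $G\fz^\circ$ by~(S).
\end{proof}

\section{Holomorphic tensors on the flag manifold}\label{flag}
Consider the vector bundle $\widetilde{\mathcal{Y}}=G\times_P(\fz\oplus\fn)$
over~$F$. Its projection to $\fz$ has fibres
$\widetilde{\mathcal{Y}}_\lambda=G\times_P(\lambda+\fn)$, which are irreducible
of dimension $\dim G/L$. In particular, $\widetilde{\mathcal{Y}}_0=T^*F$, and
$\cR$ is the ring of regular functions on this fibre. The map
$\mu[g,x]=\Ad_gx$ is proper, so its image ${\mathcal{Y}}\subset\fg$ is closed.
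By (R) and~(S), ${\mathcal{Y}}$ is smooth along $G\fz^\circ$, and it contains a
neighbourhood of $X_0$ in~$\fm_\C$. Hence $\fm_\C\subset{\mathcal{Y}}$.

Let $S$ be the ring of regular functions on~$\widetilde{\mathcal{Y}}$, graded by
dilation. Since $\widetilde{\mathcal{Y}}$ is smooth and $\mu$ is proper, $S$ is
the integral closure of $\C[{\mathcal{Y}}]$ in the function field
of~$\widetilde{\mathcal{Y}}$, and $\widetilde{\mathcal{Y}}\to\Spec S$ is
surjective. The part of $\widetilde{\mathcal{Y}}$ over $\fz^\circ$ is
$G/L\times\fz^\circ$. On this part the finite group $\Gamma=N_G(L)/L$ acts by
$$w\cdot(gL,\lambda)=(gw^{-1}L,\Ad_w\lambda),$$
and its orbits are the fibres of~$\mu$. Therefore $\Gamma$ acts on~$S$,
commuting with $G$ and with dilations, and $\Spec S^\Gamma$ is the
normalisation of~${\mathcal{Y}}$.

We also need the vanishing theorem
\begin{equation}\label{vanishing}\textstyle
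H^i(F,\bigodot^k\!TF)=0\quad\mbox{for }i>0\mbox{ and }k\geq0.\end{equation}
This is the Grauert--Riemenschneider theorem applied to $T^*F\to\fg$
(see~\cite{B1}).

\begin{prop}\label{basis}
There is a graded $G\times\Gamma$-submodule $E\subset S$, restricting
isomorphically to $\cR$ on~$T^*F$, such that $S=\C[\fz]\otimes E$. Regard
$E_V=(E\otimes V)^G$ as a space of equivariant maps $\Spec S\to V$, and suppose
that $y\in\Spec S$ lies over a point $x\in{\mathcal{Y}}$ with
$\dim\fg_x=\dim\fl$. Then
\begin{enumerate}
\item evaluation at $y$ is injective on $E_V$,
\item its image is $V^{G_x}$ if $x\in G\fz^\circ$,
\item its image contains $V^{G_x}$ if $x$ is nilpotent.
\end{enumerate}
\end{prop}
\begin{proof} The bundle $\widetilde{\mathcal{Y}}$ is an extension of the
trivial bundle $\fz$ by~$T^*F$. The $k$th symmetric power of its dual thus has a
filtration with quotients $\bigodot^i\fz^*\otimes\bigodot^{k-i}TF$.
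By~(\ref{vanishing}), $S$ is free over $\C[\fz]$ and $S/\fz^*S=\cR$. Take for
$E$ a graded $G\times\Gamma$-invariant complement to~$\fz^*S$.

If $f\in E$ vanishes on $\widetilde{\mathcal{Y}}_\lambda$, then its homogeneous
part of highest degree vanishes on~$\widetilde{\mathcal{Y}}_0$, so $f=0$. Now
lift $y$ to a point of some~$\widetilde{\mathcal{Y}}_\lambda$. The orbit of this
point has dimension at least $\dim G/L$ and is therefore dense
in~$\widetilde{\mathcal{Y}}_\lambda$. This proves~(1).

In case (2), the lift has stabiliser~$G_x$, so the image lies in~$V^{G_x}$. The
orbit of $x$ is closed, so every vector in $V^{G_x}$ is the value at $x$ of an
equivariant polynomial map $\fg\to V$. The pull-back of such a map lies in
$\C[\fz]\otimes E_V$.

In case (3) we have $\lambda=0$, and $\mu(T^*F)$ is the closure of~$Gx$. A
vector in $V^{G_x}$ defines an equivariant map $Gx\to V$. The boundary of a
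nilpotent orbit has codimension at least~$2$, so this map extends to the
normalisation of the closure. It then pulls back to~$T^*F$, where it is the
restriction of an element of~$E_V$.
\end{proof}

Let $\Gamma_0\subset\Gamma$ be the subgroup acting trivially on~$E$, and put
$$S'=S^{\Gamma_0}=\C[\fz]^{\Gamma_0}\otimes E.$$

\begin{prop}\label{lift}
The inclusion $\fm_\C\subset{\mathcal{Y}}$ lifts to a morphism
$s:\fm_\C\to\Spec S'$ that commutes with $K$ and with dilations.
\end{prop}
\begin{proof} Suppose that $w\in\Gamma$ fixes a point of $\Spec S'$ lying over
some $x$ with $\dim\fg_x=\dim\fl$. For any $V$ and any $\Phi\in E_V$, the
element $\Phi\circ w-\Phi$ of $E_V$ vanishes at this point, and so is zero by
Proposition~\ref{basis}(1). Thus $w\in\Gamma_0$. It follows that
$\Spec S'\to\Spec S^\Gamma$ is an unramified covering over such points~$x$.

Since $\fm_\C$ is normal and contains the smooth point $X_0$
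of~${\mathcal{Y}}$, the inclusion lifts uniquely to the normalisation
$\Spec S^\Gamma$. By Proposition~\ref{codim}, the regular elements of $\fm_\C$
form a simply-connected set. Over this set, therefore, there is a unique
further lift $s$ to $\Spec S'$ taking $X_0$ to the image of $(L,X_0)$. As
$\Spec S'$ is affine, $s$ extends across the irregular elements. There are only
finitely many lifts and $\C^*$ is connected, so $s$ commutes with dilations.

The group $K$ may be disconnected and needs a separate argument. Fix a closed
Weyl chamber in $\fu$ containing~$X_0$, and write each $X\in\fm$ as
$\Ad_u\lambda(X)$ with $u\in U$ and $\lambda(X)$ in this chamber. The real
regular elements form a connected set, again by Proposition~\ref{codim}. On
this set the continuous map $\lambda$ remains in the open face
containing~$X_0$, because $\dim\fg_X$ is constant. This face lies
in~$\fz^\circ$. Hence $X\mapsto(uL,\lambda(X))$ is a well-defined, continuous,
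$K$-equivariant lift over the real regular elements. Its image in $\Spec S'$
agrees with $s$ at~$X_0$, and so on all of this set. By Zariski density, $s$ is
$K$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a homogeneous basis $\Phi_1,\ldots,\Phi_N$ of $E_V$ and set
\begin{equation}\label{phi}\phi_j=\Phi_j\circ s:\fm_\C\to V.\end{equation}
These are homogeneous covariants of the same degrees as the~$\Phi_j$. By
Proposition~\ref{basis}, they are linearly independent at every regular~$X$.
For $X\in\fm_\C\cap G\fz^\circ$ they form a basis of $V^{G_X}$, which equals
$V^{\fg_X}$ because $G_X$ is connected. In particular, they
satisfy~(\ref{killing}).

Let $\phi$ be any covariant satisfying~(\ref{killing}). By
Proposition~\ref{prolong}, $\phi\wedge\phi_1\wedge\cdots\wedge\phi_N$ vanishes
near $X_0$ in~$\fm$, and hence identically. Thus $\phi=\sum c_j\phi_j$ for
unique regular functions $c_j$ on the set of regular elements. They extend to
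polynomials by Proposition~\ref{codim}, and they are $K$-invariant by
uniqueness. So the $\phi_j$ form a basis of the solutions of (\ref{killing})
over~$\cI$.

Equivalently, the homomorphism of graded algebras $S'\to\cK$ that sends $f$ to
the tensor $(u,X)\mapsto f(u\cdot s(X))$ induces an isomorphism
$\cI\otimes E\cong\cK$. It maps $\C[\fz]^{\Gamma_0}_+$ into~$\cI_+$. Therefore
it induces an isomorphism of algebras
$\cR=S'/\C[\fz]^{\Gamma_0}_+S'\cong\cK/\cI_+\cK$.
\end{proof}

\section{Dimension formul{\ae}}\label{dimensions}
Choose a Cartan subalgebra of $\fl$ and a system of positive roots for $\fg$
containing the set $\Delta$ of weights of $\fg/\fp$. Let $\rho$ be half the sum
of the positive roots and let
$$D(\nu)=\prod_{\alpha>0}
\frac{\langle\nu+\rho,\alpha\rangle}{\langle\rho,\alpha\rangle}$$
be Weyl's dimension polynomial.

\begin{cor}\label{formula}
On any compact normal homogeneous space, the space $\cK^k$ of Killing tensors
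of rank $k$ satisfies
$$\sum_{k\geq0}\dim\cK^k\,t^k=\int_K\frac{d\kappa}{\det(1-t\Ad_\kappa|_\fm)}
\;\cdot\sum_{m\in{\mathbb{Z}}_{\geq0}^\Delta}
D\Big(\sum_{\alpha\in\Delta}m_\alpha\alpha\Big)\,t^{\sum m_\alpha},$$
where $d\kappa$ is normalised Haar measure.
\end{cor}
\begin{proof} The first factor is Molien's formula for~$\cI$.
By~(\ref{vanishing}), the dimension of $H^0(F,\bigodot^k\!TF)$ is an Euler
characteristic. By the Bott--Borel--Weil theorem, it is the sum of $D(\nu)$ over
the weights $\nu$ of $\bigodot^k(\fg/\fp)$, counted with multiplicity.
\end{proof}

For a simply-connected compact symmetric space, the first factor is
$\prod(1-t^{d_i})^{-1}$, where the $d_i$ are the degrees of the restricted Weyl
group. By the duality theorem of~\cite{MN2}, the same series then counts the
Killing tensors on the non-compact dual.

For an example that is not symmetric, take $M={\mathrm{SU}}(3)/T^2$. Here $\cI$
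has three quadratic and two cubic generators, with one relation of degree~$6$,
and $\cR$ is the coordinate ring of the nilpotent cone. The series is
$$\frac{1-t^6}{(1-t^2)^3(1-t^3)^2}\cdot\frac{(1-t^2)(1-t^3)}{(1-t)^8}
=1+8t+38t^2+137t^3+\cdots.$$

\section{When Killing fields generate}
\begin{proof}[Proof of Corollary~\ref{generate}]
The Killing field of $\xi\in\fu$ is the function $\langle\xi,\Ad_uX\rangle$.
Since $s$ lifts the inclusion, its class in $\cK/\cI_+\cK=\cR$ is the component
$\langle\xi,\mu\rangle$ of the moment map. By the graded Nakayama lemma, these
fields together with $\cI$ generate $\cK$ if and only if $\C[\fg]\to\cR$ is
surjective. Now $\cR$ is the integral closure of the image of $\C[\fg]$ in the
function field of~$T^*F$. This gives the criterion.

For ${\mathfrak{sl}}(n,\C)$, the moment map is always birational onto its image,
since centralisers in the adjoint group are connected, and all nilpotent orbit
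closures are normal~\cite{KP}. If $\fk_{X_0}$ is Abelian, then so is $\fl$ by
Proposition~\ref{derived}. The moment map is then the Springer resolution of the
nilpotent cone, which is normal~\cite{Ko}.
\end{proof}

On $\CP_n$ the algebra $\cI$ is generated by the metric, which is a sum of
squares of Killing fields. So we recover \cite[Corollary~5]{E}.

The criterion can fail on the same manifold with a different metric. Take
$$M=\CP_{2n+1}={\mathrm{Sp}}(n+1)/({\mathrm{Sp}}(n)\times{\mathrm{U}}(1)),
\quad n\geq2,$$
with its normal metric, and let $V$ be the trace-free part
of~$\bigwedge^2\C^{2n+2}$. Here $L=(\C^*)^2\times{\mathrm{Sp}}(2n-2,\C)$, so by
Proposition~\ref{basis} the multiplicity of $V$ in $\cR$ is $\dim V^L=2$. Any
$x\in\fn$ has $x^5=0$ and $\operatorname{rank}x^4\leq1$. Jordan blocks of odd
size occur in pairs, so $x^4=0$. The equivariant polynomial maps $\fg\to V$ are
generated over the invariants by the trace-free parts of $x^2,x^4,\ldots$, so
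$V$ occurs at most once in the image of~$\C[\fg]$. Thus the invariant tensors
and the Killing fields from $\fu$ do not generate.

\section{Conformal Killing tensors}
Suppose now that $\dim M\geq3$, so that the null cone $C$ is irreducible and
normal. Let $\phi$ be a homogeneous covariant satisfying (\ref{killing})
on~$C$. To prove Theorem~\ref{conformal}, we must show that $\phi$ agrees on $C$
with an $\cI$-linear combination of the covariants~(\ref{phi}). We may then take
the homogeneous part of this combination of the same degree as~$\phi$.

\begin{prop}
Theorem~\ref{conformal} holds if $r\geq2$.
\end{prop}
\begin{proof} By Proposition~\ref{codim} and~(S), the set $C\cap G\fz^\circ$ is
non-empty and open in~$C$. Let $X\neq0$ be one of its points, and put
$$\fs=(\fk_\C\cap\fg_X)+\C X\subset\fg_X.$$
Then $\fs$ annihilates~$\phi(X)$. Since $X$ is semisimple, differentiating along
$C$ shows that (\ref{derivative}) holds for all $Y\in\fm_\C$ orthogonal to~$X$.
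The vectors $\pi_X(Y)$ so obtained fill out the orthogonal complement
$\fs^\perp$ of $\fs$ in~$\fg_X$.

By Proposition~\ref{derived}, $\fs$ contains $[\fg_X,\fg_X]$. So $\phi(X)$ is a
sum of vectors on which $\fg_X$ acts by distinct characters~$\nu$, each of which
vanishes on $\fs+\fs^\perp$. Regarded as an element of~$\fg_X$, such a $\nu$
lies in $\fs\cap\fs^\perp$ and is therefore null. But $\fg_X$ is conjugate
to~$\fl$, and the characters of $\fl$ occurring in $V$ lie in~$i\fu$, where the
form is definite. Hence $\nu=0$ and $\phi(X)\in V^{\fg_X}$.

It follows that $\phi=\sum c_j\phi_j$ on the regular elements of~$C$, for unique
regular functions~$c_j$. The irregular elements have codimension at least $2$
in~$C$, by Proposition~\ref{codim}. So the $c_j$ extend to $K$-invariant regular
functions on~$C$. Extending them to polynomials and averaging over~$K$, we see
that they are restrictions of elements of~$\cI$.
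\end{proof}

The case $r=1$ is governed by the following proposition. It is related to
Panyushev's study~\cite{P1} of homogeneous spaces of rank one, but we give a
direct proof.

\begin{prop}\label{rankone}
If $r=1$, then either $K$ is transitive on the unit sphere in~$\fm$, or $M$ is
locally isometric to a round\/ $3$-sphere.
\end{prop}
\begin{proof} For generic $X\in\fm$ we have $\fu_X=\fk_X\oplus\R X$. The
gradient at $X$ of an invariant polynomial on $\fu$ lies in~$\fu_X$, so every
such polynomial is constant on the unit sphere in~$\fm$. Hence all unit vectors
in $\fm$ are conjugate under~$U$. As $\dim\fk_X$ is smallest for generic~$X$, it
follows that $\fu_X=\fk_X\oplus\R X$ for every $X\neq0$, with $\dim\fk_X$
constant.

Fix $X\neq0$ and let $N$ be the orthogonal complement of $[\fk,X]$ in~$\fm$. All
non-zero $K$-orbits have the same dimension, so $\fk_X$ acts trivially on~$N$ by
the slice theorem. Also
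$$\dim N=2\dim M-1-\dim\fu/\fu_X$$
is odd. If $\dim N=1$, then $K$ is transitive on the unit sphere, so suppose
that $\dim N\geq3$.

Let ${\mathfrak{c}}$ be the centraliser of $\fk_X$ in~$\fu$, and let $\fs$ be
the orthogonal complement in ${\mathfrak{c}}$ of the central subalgebra
${\mathfrak{c}}\cap\fk_X$. Then $\fs$ is a compact Lie algebra containing~$N$,
in which the centraliser of $X$ is~$\R X$. Therefore
$N=\fs\cong{\mathfrak{su}}(2)$.

Choose $Y\in\fs$ independent of~$X$. Since $[\fs,\fs]\subset\fm$, the space
$[\fk,Y]$ is orthogonal to~$\fs$, so it lies in $[\fk,X]$. Hence
$A=(\ad X)^{-1}\ad Y$ is a well-defined endomorphism of $\fk/\fk_X$. For
$\xi,\eta\in\fk$,
$$\langle[X,\xi],[Y,\eta]\rangle-\langle[Y,\xi],[X,\eta]\rangle
=\langle[X,Y],[\xi,\eta]\rangle=0,$$
so $A$ is self-adjoint for the inner product
$\langle[X,\xi],[X,\eta]\rangle$. If $\fk\neq\fk_X$, then $A$ has a real
eigenvalue~$c$, and $\fk_{Y-cX}$ strictly contains~$\fk_X$. This is impossible.
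So $\fk=\fk_X$ and $\fm=\fs$, and $M$ is locally ${\mathrm{SU}}(2)$ with a
bi-invariant metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conformal}]
It remains to treat $r=1$. By Proposition~\ref{rankone} and the classification
of isotropic Riemannian manifolds~\cite[\S8.12]{W}, $M$ is $\CP_n$ or
${\mathbb{HP}}_n$ with $n\geq2$, or the Cayley plane. The assertion depends only
on the metric, so we may take $U$ to be the adjoint group of type $A_n$,
$C_{n+1}$, or~$F_4$, respectively. Then $K$ is transitive on the unit sphere and
$r=1$.

By Proposition~\ref{codim}, there is a regular $X\in C$. All invariant
polynomials of positive degree vanish on~$C$, so $X$ is nilpotent. By
semicontinuity, $\dim(\fk_\C\cap\fg_X)\geq\dim\fl-1$, and hence
$$\fg_X=(\fk_\C\cap\fg_X)\oplus\C X.$$
This has two consequences. Firstly, $\fg_X$ annihilates~$\phi(X)$. Secondly,
the orbit of $X$ under $K_\C$ has the same dimension $\dim M-1$ as that
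of~$X_0$, so it is dense in~$C$.

The element $X$ lies in the Richardson orbit of~$P$. For ${\mathbb{HP}}_n$ we
have $\fl={\mathfrak{gl}}(2,\C)\oplus{\mathfrak{sp}}(2n-2,\C)$, and this is the
even orbit with Jordan type $(3,3,1^{2n-4})$. For the Cayley plane,
$[\fl,\fl]$ has type~$B_3$ and it is the even orbit~$\tilde A_2$. For these
orbits, and for all orbits in type~$A$, the centraliser in the adjoint group is
connected~\cite[\S6.1 and \S8.4]{CM}. So $\phi(X)\in V^{G_X}$. By
Proposition~\ref{basis}(3), there are constants $c_j$ such that
$\phi-\sum c_j\phi_j$ vanishes at~$X$. By equivariance it vanishes on~$C$.
\end{proof}

A tensor is Killing if its product with the metric is Killing. So, in the
situation of Theorem~\ref{conformal}, the complexified conformal Killing tensors
are the quotient of $\cK$ by the ideal generated by the metric. Their dimensions
are given by $1-t^2$ times the series in Corollary~\ref{formula}. On $\CP_n$
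this quotient is~$\cR$, and Corollary~\ref{cpn} follows from
Corollary~\ref{generate}. On $\CP_2$ in rank $3$ the dimension is $119-8=111$.
(The figure $119$ quoted in~\cite[\S5]{E} agrees with this only if the
$8$-dimensional space of pure trace Killing tensors is included.)

\section{Geodesic orbit metrics}\label{orbit}
To compare different metrics on~$M$, let us view symmetric tensors as functions
on $T^*M=U\times_K\fm$. The Killing tensors are then those that Poisson commute
with the Hamiltonian. Write $h=\frac12\langle X,X\rangle$ for the Hamiltonian of
the normal metric. A $U$-invariant metric is a {\em geodesic orbit metric\/} if
each of its geodesics is an orbit of a one-parameter subgroup of~$U$. Metrics
that are naturally reductive with respect to $U$ are examples.

\begin{thm}\label{go}
Let $h'$ be the Hamiltonian of a $U$-invariant metric on~$M$. If all invariant
symmetric tensors are Killing for this metric, then it is a geodesic orbit
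metric. Conversely, suppose that it is a geodesic orbit metric. Then, among the
real numbers $c$ for which $h'+ch$ is positive definite, there are at most $r$
for which the complexified algebra of Killing tensors of $h'+ch$ differs
from~$\cK$.
\end{thm}
\begin{proof} Invariant tensors separate the $U$-orbits in~$T^*M$. If they are
all Killing, then the Hamiltonian vector field of $h'$ is tangent to these
orbits. Being $U$-invariant, it has orbits of one-parameter subgroups as its
integral curves.

Conversely, for a geodesic orbit metric this vector field is generated at
$[1,X]$ by some $\eta(X)\in\fu$. Conservation of the momentum $\Ad_uX$ gives
$\eta(X)\in\fu_X$. The Killing equation for $h'+ch$ is then
\begin{equation}\label{pencil}(\eta(X)+cX)\cdot\phi(X)=0.\end{equation}
By Proposition~\ref{prolong}, every solution of (\ref{killing})
solves~(\ref{pencil}).

On a small connected neighbourhood $\Omega$ of $X_0$ in~$\fm$, the dimension of
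$\fk_X$ is constant. We may choose $\eta$ to be analytic there, and write
$X=\Ad_{u(X)}\lambda(X)$ with $u$ and $\lambda$ analytic, $u(X_0)=1$, and
$\lambda(X)\in\fz^\circ$. At $X_0$ we have $d\lambda=\pi_{X_0}|_\fm$, which has
image~$\fa$. Put $\zeta=\Ad_u^{-1}\eta$, a function with values in~$\fl$.

Suppose that $\phi$ solves (\ref{pencil}) but not~(\ref{killing}). By
Proposition~\ref{derived}, $u^{-1}\phi$ is annihilated by $[\fl,\fl]$. It is
therefore a sum of analytic components on which $\fl$ acts by characters. The
component belonging to some character $\nu\neq0$ is non-zero on a dense subset
of~$\Omega$. By continuity, $\nu$ vanishes on $\Ad_u^{-1}\fk_X$ and on
$\zeta+c\lambda$ throughout~$\Omega$. Regarding $\nu$ as an element of~$\fl$, we
obtain at~$X_0$
$$\nu\in\fa_\C\quad\mbox{and}\quad
\langle\nu,d\zeta\rangle=-c\,\langle\nu,d\lambda\rangle.$$
The map $\nu\mapsto\langle\nu,d\lambda\rangle$ is injective on~$\fa_\C$. As with
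eigenvectors, characters $\nu$ belonging to distinct values of $c$ are
consequently linearly independent. So there are at most $r$ such values.
\end{proof}

Exceptional values do occur. The round metric on
$S^{2n+1}={\mathrm{U}}(n+1)/{\mathrm{U}}(n)$ is a geodesic orbit metric with
more Killing fields than the normal one. We do not determine the Killing tensors
at the exceptional values in general.

\section{Poincar\'e series}\label{series}
Let $H_n(t)=\sum_k\dim\cK^k\,t^k$ for $M=\CP_n$. Write $L_j$ for the Legendre
polynomials and set
$$P_{2n-1}(w)=\frac1{2n^2}\int_{-1}^{2w-1}
\Big[\sum_{j=0}^{n-1}(2j+1)L_j(x)\Big]^2dx,\qquad
A_{a,b}(t)=\sum_k\binom ak\binom bkt^k.$$
In~\cite[\S7]{E}, Eastwood tabulates the numerators of~$H_n$, notes the lack of
a direct formula for them, and conjectures the second of the following
expressions.

\begin{thm}
For all $n\geq1$,
$$H_n(t)=\frac{A_{n,n}A_{n-1,n-1}-A_{n,n-1}^2}{t(1-t)^{4n-1}}
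=-\frac1{t(1-t)^{2n}}P_{2n-1}\Big(\frac t{t-1}\Big).$$
\end{thm}
\begin{proof} By~\cite[Theorem~4]{E}, $H_n(t)=(1-t)\sum_kb_kt^k$, where $b_k$ is
the sum of the squared dimensions of the irreducible representations of
${\mathrm{GL}}(n+1,\C)$ whose Young diagrams have $k$ boxes and at most two
rows. By Cauchy's formula, $\sum b_kt^k$ is the Hilbert series of the variety of
$(n+1)\times(n+1)$ matrices of rank at most~$2$. By Conca and Herzog~\cite{CH},
this series is $\det(A_{n+1-i,n+1-j})_{i,j=1,2}\big/t(1-t)^{4n}$. This gives the
first expression.

Now put $y=(1+t)/(1-t)$, $\sigma=L_n+L_{n-1}$, and $\delta=L_n-L_{n-1}$. The
classical identity $A_{n,n}=(1-t)^nL_n(y)$, together with the binomial identity
$2A_{n,n-1}=A_{n,n}+(1-t)A_{n-1,n-1}$, turns the first expression into
$$H_n(t)=\frac{Q(y)}{t(1-t)^{2n}},\quad\mbox{where}\enskip
Q(y)=\frac{y-1}{4(y+1)}\,\sigma(y)^2-\frac14\,\delta(y)^2.$$
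The Legendre recurrences give $(y-1)\sigma'=n\delta$ and $(y+1)\delta'=n\sigma$.
Therefore
$$Q'(y)=\frac{\sigma(y)^2}{2(y+1)^2}\quad\mbox{and}\quad Q(1)=0.$$
By Christoffel's formula, $\sum_{j=0}^{n-1}(2j+1)L_j(x)=n\delta(x)/(x-1)$, and
$\delta(-x)=(-1)^n\sigma(x)$. For $w=t/(t-1)$ we have $2w-1=-y$, so the
substitution $x=-z$ gives
$$P_{2n-1}(w)=-\frac12\int_1^y\frac{\sigma(z)^2}{(z+1)^2}\,dz=-Q(y),$$
which is the second expression.
\end{proof}

\end{document}
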